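\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\Cent}{C}
\DeclareMathOperator{\Orth}{O}

\title{A Finiteness Theorem for Saturated Fusion Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A saturated fusion system $\F$ on a finite $p$-group $P$ is generated by the automorphisms of $P$ and of its essential subgroups. We prove that the index of $\Orth_p(\F)$ in $P$ is bounded in terms of the size of these data: the number of classes of generating subgroups, their indices, and the orders of their outer automorphism groups in $\F$. Hence only finitely many non-abelian simple fusion systems, exotic or not and over all primes, have data of a given size. The proof studies a random walk on the conjugates of a central element.
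\end{abstract}

\section{Introduction}

Let $\F$ be a saturated fusion system on a finite $p$-group $P$. A subgroup $Q$ controls fusion if $\F=\Norm_\F(Q)$, and $\Orth_p(\F)$ is the largest such subgroup. Craven \cite{craven} gave a unified treatment of the criteria for a given subgroup to control fusion, and showed that $p$-soluble systems are constrained. It is harder to show that such a subgroup exists. The ZJ-theorem \cite{kl} and the form of Thompson Factorization in \cite{craven} assume that $\F$ is $Qd(p)$-free, and so reach only soluble systems. Here we prove an existence theorem in which the only hypothesis is on the size of the generators supplied by Alperin's fusion theorem.

Call $\F$ \emph{$d$-bounded} if $|\Out_\F(E)|\leq d$ whenever $E$ is essential or $E=P$.

\begin{thma}\label{A}
There is a function $f_1$ with the following property. Let $p$ be any prime, and let $\F$ be a $d$-bounded saturated fusion system on a finite $p$-group $P$. If $\F$ has at most $d$ conjugacy classes of essential subgroups, all of index at most $d$ in $P$, then
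\[ |P:\Orth_p(\F)|\leq f_1(d).\]
\end{thma}

Nothing is assumed about the order, rank, class or exponent of the essential subgroups, or about how their automorphisms act. For simple systems we get the following.

\begin{thma}\label{B}
For each $d$, and over all primes, only finitely many saturated fusion systems with $\Orth_p(\F)=1$ satisfy the hypotheses of Theorem \ref{A}. In particular, only finitely many non-abelian simple fusion systems do so.
\end{thma}

The $2$-fusion systems of the groups $\mathrm{SL}_n(2)$ show that the number of classes must be bounded, and those of the groups $\mathrm{PSL}_2(q)$ with $q$ odd show that the indices must be bounded. We do not know whether the bound on $|\Out_\F(E)|$ is needed.

The closest earlier results deal with two generating subgroups, and obtain their bounds from a classification. They include the work of Goldschmidt \cite{goldschmidt}, Fan \cite{fan}, and Delgado and Stellmacher \cite{ds} on amalgams, and that of van Beek \cite{vanbeek} on fusion systems with two $\Aut_\F(P)$-invariant essential subgroups. Theorem \ref{A} allows any number of essential subgroups, normal in $P$ or not. The analogous statement for abstract amalgams of three or more groups is false, as Morgan, Spiga and Verret showed \cite{msv}; it is saturation that makes the difference.

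Theorem \ref{A} follows from a result on control of fusion that restricts neither the number nor the indices of the essential subgroups.

\begin{thma}\label{C}
There is a function $f_2$ with the following property. Let $\F$ be a $d$-bounded saturated fusion system on $P$, and let $\phi_1,\dots,\phi_k$ be morphisms in $\F$ whose domains have index at most $m$ in $P$. Then $P$ has a normal subgroup $Q$, of index at most $f_2(d,k,m)$, that lies in the domain of each $\phi_i$ and satisfies $Q\phi_i=Q$.
\end{thma}

For systems of characteristic $p$-type, a bound on outer automorphism groups alone gives a dichotomy.

\begin{thma}\label{D}
There is a function $f_3$ with the following property. Let $\F$ be a saturated fusion system on $P$ such that $\Norm_\F(X)$ is constrained whenever $1\neq X\trianglelefteq P$, and $|\Out_\F(R)|\leq d$ for all $\F$-centric, $\F$-radical subgroups $R$. Then either $|P|\leq f_3(d)$, or $P$ has a non-trivial normal subgroup $Q$, of index at most $d$, such that $\Norm_\F(Q)$ contains $\Norm_\F(X)$ whenever $1\neq X\trianglelefteq P$.
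\end{thma}

The functions are effective but very large. The classification of the finite simple groups enters only through Theorem \ref{fong} below. It is not needed when $p=2$, nor for Theorem \ref{D}.

The idea of the proof is to move a small abelian normal subgroup $Z$ by a random sequence of generators. When two of its images first fail to commute, their commutator lies in both. This observation comes from the amalgam method (see \cite{sims,goldschmidt}), and it shows that the random walk returns to $Z$ with at least polynomial probability. On the other hand, the conjugates of $Z$ generate a module of linear growth, and this will force returns to be rarer than that. The tool for the second step is a filtration of Harder--Narasimhan type \cite{hn}, in the form familiar from principal partitions of polymatroids \cite{fujishige}.

Section \ref{fusion} contains the material on fusion systems and states the technical result, Theorem \ref{main}. Its proof occupies Sections \ref{prelims} to \ref{walk}, and the theorems above are deduced in Section \ref{final}. Maps act on the right, and $\theta_g$ denotes conjugation by $g$.

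\section{Fusion Systems}\label{fusion}

We use the terminology of \cite{ako,craven}. Let $\F$ be a saturated fusion system on $P$, and let $X$ be fully normalized. The following facts are standard \cite[Section I.2]{ako}.
\begin{enumerate}
\item[(F1)] $\Aut_P(X)$ is a Sylow $p$-subgroup of $\Aut_\F(X)$. If $X\Cent_P(X)\leq Y\leq\Norm_P(X)$, then every element of $\Aut_\F(X)$ normalizing $\Aut_Y(X)$ extends to an element of $\Aut_\F(Y)$. Also, $X$ is $\F$-centric if and only if $\Cent_P(X)\leq X$.
\item[(F2)] If $X'$ is $\F$-conjugate to $X$, then some morphism $\Norm_P(X')\to\Norm_P(X)$ in $\F$ maps $X'$ to $X$.
\end{enumerate}
The subgroup $X$ is \emph{essential} if it is $\F$-centric and $\Out_\F(X)$ has a strongly $p$-embedded subgroup. By Alperin's fusion theorem \cite[Theorem I.3.5]{ako}, every morphism is a composite of restrictions of automorphisms of $P$ and of essential subgroups. By (F2) and induction on the index, one essential subgroup from each class suffices.

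We need one result on finite groups. For $p=2$ it is proved without the classification in \cite{hm80}.

\begin{thm}[Fong \cite{fong}, Hartley--Meixner \cite{hm81}]\label{fong}
If a finite group $G$ has an element $x$ of prime order $p$, then the index of the Fitting subgroup of $G$ is bounded in terms of $|\Cent_G(x)|$.
\end{thm}

\begin{lem}\label{outbound}
If $\F$ is $d$-bounded and $X\leq P$, then $|\Out_\F(X)|$ is bounded in terms of $d$ and $|P:X|$.
\end{lem}
\begin{proof}
Use induction on $|P:X|$. We may assume that $X$ is proper, fully normalized and not essential. Write $G=\Out_\F(X)$. If $Y>X$ is as in (F1), then
\[ |\Norm_G(\Out_Y(X))|\leq|\Out_\F(Y)|\,|Y:X|,\]
which is bounded by induction. If $X$ is not centric, then $Y=X\Cent_P(X)$ gives the result.

Otherwise we obtain a bound $c$ for the orders of the normalizers of all non-trivial $p$-subgroups of $G$. If $\Out_P(X)$ has a unique subgroup $U$ of order $p$, then $G=\Norm_G(U)$, since $G$ has no strongly $p$-embedded subgroup. If not, $G$ contains a subgroup $W\cong C_p\times C_p$. The $p'$-part of the Fitting subgroup is the product of the centralizers in it of the non-trivial elements of $W$ \cite[Theorem 5.3.16]{gorenstein}, so it has order at most $c^{p^2}$. Since $p\leq c$ and $|\Orth_p(G)|\leq c$, Theorem \ref{fong} bounds $|G|$.
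\end{proof}

\begin{defn}
A \emph{pair} on a $p$-group $P$ consists of a subgroup $R$ and a group $A$ with $\Aut_P(R)\leq A\leq\Aut(R)$. It is \emph{irreducible} if
\[ A=\langle\theta_s^{\,A}\rangle\Aut_P(R)\qquad\text{for all }s\in\Norm_P(R)\setminus R,\]
and it \emph{lies in $\F$} if $A\leq\Aut_\F(R)$. The \emph{core} of a family of pairs $(R_j,A_j)$ is the largest normal subgroup of $P$ that is contained in every $R_j$ and invariant under every $A_j$.
\end{defn}

Every pair with $R=P$ is irreducible.

\begin{lem}\label{generation}
Let $\F$ be $d$-bounded, and let $\phi$ be a morphism whose domain has index at most $m$. Then $\phi$ is a composite of restrictions of automorphisms taken from irreducible pairs $(R,A)$ lying in $\F$, with $|P:R|\leq m$. The number of pairs needed is bounded in terms of $d$ and $m$.
\end{lem}
\begin{proof}
Use induction on the index of the domain, starting with the pair $(P,\Aut_\F(P))$. By (F2), we may assume that $\phi$ is an automorphism of a proper, fully normalized subgroup $X$. By (F1), we may assume that $X$ is centric.

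Write $G=\Out_\F(X)$ and $S=\Out_P(X)$. Let $G_0$ be generated by the groups $\Norm_G(U)$ for $1\neq U\leq S$, and by the images of all irreducible pairs $(X,A)$ lying in $\F$. Suppose that $G_0\neq G$, and choose $L$ minimal subject to $S\leq L\not\leq G_0$. Let $1\neq s\in S$ and $N=\langle s^L\rangle$. The Frattini argument gives $L=N\Norm_L(S\cap N)$, so $N\not\leq G_0$, and hence $L=NS$. Thus $L$ is the image of an irreducible pair, a contradiction.

Therefore $G_0=G$. By Lemma \ref{outbound}, the image of $\phi$ is a product of boundedly many of the listed generators. Those in $\Norm_G(U)$ extend to larger subgroups by (F1), as do inner automorphisms, so induction applies to them.
\end{proof}

We can now state the technical result, which concerns only $p$-groups.

\begin{thm}\label{main}
Let $(R_j,A_j)$, for $1\leq j\leq k$, be irreducible pairs on a finite $p$-group $P$. Let $C_j$ be the core of the family with the $j$th pair removed, and let $B_j\leq\Aut(C_j)$ be generated by $\Aut_P(C_j)$ and the restrictions of the $A_i$ for $i\neq j$. Suppose that, for all $j$, the numbers
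\[ k,\quad |P:R_j|,\quad |A_j:\Aut_P(R_j)|,\quad |P:C_j|,\quad |B_j:\Aut_P(C_j)| \]
are at most $e$. Then the index in $P$ of the core of the whole family is bounded in terms of $e$.
\end{thm}

\section{Preliminaries}\label{prelims}

Until the end of Section \ref{walk} we assume the hypotheses of Theorem \ref{main}, and `bounded' means bounded in terms of $e$. The hypotheses pass to the quotient by the core, so we assume that the core is trivial and that $P\neq1$. Then some $R_j$ is proper, so $p\leq e$.

A \emph{letter} is either an inner automorphism of $P$ or a partial map $\theta_x\alpha\theta_y$, with $x,y\in P$ and $\alpha\in A_j$ for some $j$. A \emph{word} of length $m$ is a composite of $m$ letters, taken on the largest subgroup on which it is defined. This subgroup has index at most $e^m$. The identity is a letter, and the set of letters is closed under inversion and under composition with inner automorphisms.

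Call two words \emph{equivalent} if they differ by an inner automorphism on the left. Splitting $y$ over the cosets of $\Norm_P(R_j)$, and then $\alpha$ over the cosets of $\Aut_P(R_j)$, shows that there are at most $e^3+1$ classes of letters. Working from right to left, there are at most $(e^3+1)^m$ classes of words of length $m$.

Let $P_m$ be the intersection of the domains of all words of length $m$. It is normal in $P$, and its index is bounded in terms of $e$ and $m$. We have $P_{m+l}\,\omega\leq P_m$ if $\omega$ has length $l$. The intersection of all the $P_m$ is the core, so there is a largest $n$ with $P_n\neq1$. \emph{It suffices to bound $n$}, and so we may assume that $n$ exceeds any given bounded number.

The corresponding series for the family without the $j$th pair descends strictly until it reaches $C_j$, so $P_e\leq C_j$. Since $\Aut_P(C_j)$ has at most $e$ cosets in $B_j$, every element of $B_j$ is the restriction of a word of length $e$. We fix $c=e+1$.

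We will twice use the following remark: if $T\trianglelefteq P$ and $T\not\leq P_1$, then $T\not\leq R_j$ for some $j$, and therefore $\Norm_T(R_j)\not\leq R_j$.

\begin{lem}\label{rigid}
If $s\in P\setminus P_1$ and $1\neq X\leq P_c$, then there is a word $\omega$ of length $c$ such that $s$ does not normalize $X\omega$.
\end{lem}
\begin{proof}
The intersection $T$ of the subgroups $\Norm_P(X\omega)$ is normal in $P$. Suppose that $T\not\leq P_1$, and choose $t\in\Norm_T(R_j)\setminus R_j$. For $\beta\in B_j$ and $\alpha\in A_j$, the element $t$ normalizes $X\beta\alpha^{-1}$. Hence $X\beta$ is invariant under $\langle\theta_t^{\,A_j}\rangle$. The subgroup $\langle X\beta:\beta\in B_j\rangle$ of $P_1$ is therefore invariant under $B_j$ and, by irreducibility, under $A_j$. So it lies in the core, a contradiction.
\end{proof}

Fix an element $z$ of order $p$ in $P_n\cap\mathrm Z(P)$.

\begin{lem}\label{linear}
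There is a bounded integer $D$ such that $\log_p|P_{n-m}|\leq D(m+1)$ for $0\leq m\leq n$.
\end{lem}
\begin{proof}
Since $z\notin P_{n+1}$, there is a word $\rho$ of length $n$ such that $t=z\rho\notin P_1$. The word $\rho^{-1}$ is defined on a subgroup of index at most $e^m$ in $P_{n-m}$. That subgroup commutes with $t$, because $z$ is central.

Apply the remark above to $\langle t^P\rangle$, and work modulo $P_1$. We find $j$ and an element $s\in\Norm_P(R_j)\setminus R_j$ that is a product of at most $|P:P_1|$ conjugates of $t$. Thus
\[ |P_{n-m}:\Cent_{P_{n-m}}(s)|\leq e^{m|P:P_1|}.\]
The group $\langle\theta_s^{\,A_j}\rangle$ is transitive on the at most $e$ cosets of $\Aut_P(R_j)$ in $A_j$. Hence there are at most $e$ elements $\alpha_i\in A_j$ such that $K=\langle\theta_s^{\alpha_i}\rangle$ satisfies $A_j=K\Aut_P(R_j)$. Choose also at most $e^2$ elements $\beta_l\in B_j$ such that every element of $B_j$ has the form $\beta_l\theta_y$ with $y\in\Norm_P(R_j)$.

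Let $W$ consist of those $x\in P_{n-m+c}$ for which all of the elements $x\beta_l\alpha_i^{-1}$ commute with $s$. This is a subgroup of index at most $e^{me^3|P:P_1|}$ in $P_{n-m+c}$. If $x\in W$ then $K$ fixes $x\beta_l$, so the $A_j$-orbit of $x\beta_l$ is its $\Norm_P(R_j)$-orbit. Hence the $B_j$-orbit of $x$ is $A_j$-invariant, and so lies in the core. Therefore $W=1$.

Replacing $m$ by $m+c$ proves the lemma for $m\leq n-c$. The remaining cases follow since $|P:P_c|$ is bounded.
\end{proof}

Write $\gamma_h(P)$ for the terms of the lower central series. Set $r_1=1$ and $r_{h+1}=2r_h+2c$.

\begin{lem}\label{central}
If $n\geq r_h$, then $\gamma_h(P)\not\leq P_{r_h}$. Consequently, there are $t\in\gamma_h(P)$ and a word $\rho$ of length less than $r_h$ with $t\rho\in P\setminus P_1$.
\end{lem}
\begin{proof}
The second statement follows from the first by the definition of $P_m$. The first holds for $h=1$, as some $R_j$ is proper. Assume both for $h$, and write $r=r_h$ and $s=t\rho$. Suppose that $n\geq 2r+2c$ and $\gamma_{h+1}(P)\leq P_{2r+2c}$. For $x\in P_r$ we have
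\[ [x,s]=[x\rho^{-1},t]\rho\in P_{r+2c}.\]
If $\omega$ has length $c$, then $P_{r+2c}\leq P_{r+c}\,\omega\leq P_r$, so $s$ normalizes $P_{r+c}\,\omega$. This contradicts Lemma \ref{rigid}.
\end{proof}

For $m\leq n$, let $V_m$ be generated by the elements $z\omega$, where $\omega$ has length $m$. The $V_m$ form an ascending series of normal subgroups of $P$, with $V_m\leq P_{n-m}$. Suppose that $\omega$ and $\omega'$ have lengths $l$ and $m$, with $l+m\leq n$. Then $\omega^{-1}$ is defined on both $z\omega$ and $z\omega'$, and sends the first to a central element. Thus
\begin{equation}\label{commute}
[V_l,V_m]=1\qquad\text{if }l+m\leq n.
\end{equation}
In particular, if $2m\leq n$ then $V_m$ is elementary abelian, of rank at most $D(m+1)$. Put $Z=V_c$. This is an abelian normal subgroup of bounded order, and Lemma \ref{rigid} applied to $\langle z\rangle$ gives
\begin{equation}\label{centralizer}
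\Cent_P(Z)\leq P_1.
\end{equation}

\section{Filtrations}\label{filtrations}

In this section $H$ is any finite $p$-group, $\ell(X)=\log_p|X|$, and $\|\cdot\|$ is the Euclidean norm on functions. A \emph{weight} on $H$ is a non-negative class function $f$ with $f(1)=0$ and $\|f\|=1$. We regard $\pi=f^2$ as a probability measure.

For $a>0$ and $X\trianglelefteq H$, write $v_a(X)=\pi(X)-a\ell(X)$. For normal subgroups $X$ and $Y$ we have $\pi(XY)+\pi(X\cap Y)\geq\pi(X)+\pi(Y)$, and so
\[ v_a(X\cap Y)+v_b(XY)\geq v_a(X)+v_b(Y)+(a-b)\,\ell(X/X\cap Y).\]
Hence among the normal subgroups maximizing $v_a$ there is a smallest, $X(a)$, and a largest, $X^+(a)$, and $X^+(a)\leq X(b)$ if $a>b$. By continuity in $a$, there is a function $\lambda:H\to[0,\infty]$ such that
\[ X(a)=\{\lambda>a\},\qquad X^+(a)=\{\lambda\geq a\}.\]
We call $\lambda$ the \emph{slope} of $f$, and $X^+(a)/X(a)$ the \emph{layer} at $a$. The slope is finite away from the identity, and positive on the support of $f$.

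If a normal subgroup $H_0$ contains the support, then the slope vanishes outside $H_0$ and may be computed in $H_0$. Indeed, the maximizers for $H$ lie in $H_0$, and the extreme maximizers for $H_0$ are normal in $H$ by uniqueness.

If $Y\trianglelefteq H$ and $X(a)\leq Y\leq X^+(a)$, then maximality gives
\begin{equation}\label{semistable}
\pi(Y\setminus X(a))\leq a\,\ell(Y/X(a)),
\end{equation}
with equality for $Y=X^+(a)$. Summing these equalities over the layers, we see that if $\ell(H)\leq N$ then $X(a)\neq1$ for all $a<1/N$.

Now let $f'$ be a second weight, with measure $\pi'$ and slope $\mu$. There is a list $(a_i,b_i)$ of $\ell(H)$ pairs of non-negative numbers such that, for all $a,b\geq0$,
\[ \ell(\{\lambda\geq a,\ \mu\geq b\})=|\{i:a_i\geq a,\ b_i\geq b\}|.\]
To obtain it, let $(a,b)$ occur with multiplicity $\ell$ of the quotient of $\{\lambda\geq a,\mu\geq b\}$ by the product $\{\lambda>a,\mu\geq b\}\{\lambda\geq a,\mu>b\}$. We call this the \emph{list of $(f,f')$}.

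If $u\neq1$ and $\lambda(u)=a>0$, let $\bar\mu(u)$ be the maximum of $\mu$ on the coset $uX(a)$. Thus $\bar\mu(u)\geq\mu(u)$. Sums against a measure are taken over its support.

\begin{lem}\label{dominate}
If $\Phi(a,b)$ is non-decreasing in $b$, then
\[ \sum_u\pi(u)\Phi(\lambda(u),\bar\mu(u))\leq\sum_ia_i\Phi(a_i,b_i).\]
The same therefore holds with $\mu$ in place of $\bar\mu$.
\end{lem}
\begin{proof}
Fix $a>0$. The set $\{\lambda=a,\ \bar\mu\geq b\}$ is $Y\setminus X(a)$, where $Y=\{\lambda\geq a,\ \mu\geq b\}X(a)$. By (\ref{semistable}) its measure is at most $a\,|\{i:a_i=a,\ b_i\geq b\}|$, with equality when $b=0$. Now sum by parts in $b$, and then sum over $a$.
\end{proof}

Define
\[ \tau(a,b)=\frac{b-a}{b+a},\qquad\tau(0,0)=0,\qquad\tau^-=\max(-\tau,0).\]
The function $\tau$ is antisymmetric, takes values in $[-1,1]$, and is non-decreasing in $b$. The next lemma says that nearby weights have nearby slopes. It is important that the third sum in it is not a sum of squares.

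\begin{lem}\label{energy}
Write $\tau(u)=\tau(\lambda(u),\mu(u))$, $\bar\tau(u)=\tau(\lambda(u),\bar\mu(u))$ and $\tau_i=\tau(a_i,b_i)$. Each of the non-negative sums
\[ S_1=\sum_u(\pi(u)+\pi'(u))\tau(u)^2,\qquad S_2=\sum_i(a_i+b_i)\tau_i^2,\qquad S_3=\sum_u\pi(u)(\bar\tau(u)-\tau(u))\]
is at most $32\|f-f'\|^2$.
\end{lem}
\begin{proof}
The function $\psi(x)=x+x^2/4$ has derivative at least $1/2$ on $[-1,1]$. Apply Lemma \ref{dominate} with $\Phi(a,b)=\psi(\tau(a,b))$, first to $(f,f')$ and then to $(f',f)$. This gives
\[ \sum_u\pi(u)\psi(\tau(u))+\tfrac12S_3\leq\sum_ia_i\psi(\tau_i),\qquad\sum_u\pi'(u)\psi(-\tau(u))\leq\sum_ib_i\psi(-\tau_i).\]
Adding, and using $(a_i-b_i)\tau_i=-(a_i+b_i)\tau_i^2$, we get
\[ \tfrac14S_1+\tfrac34S_2+\tfrac12S_3\leq\sum_u(\pi'(u)-\pi(u))\tau(u).\]
Pointwise, $|\pi'-\pi|\,|\tau|=|f'-f|(f+f')|\tau|\leq4(f-f')^2+\frac18(\pi+\pi')\tau^2$. Hence $\frac18S_1+\frac34S_2+\frac12S_3\leq4\|f-f'\|^2$.
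\end{proof}

For $N\geq\ell(H)$, let $J$ denote the interval $[1/(2N),1/N)$. Since $y-x=(x+y)\tau(x,y)$, we have
\begin{equation}\label{length}
\operatorname{length}(J\cap[x,y])\leq2\tau(x,y)/N\qquad(0\leq x\leq y).
\end{equation}

\begin{lem}\label{crossing}
Let $w_i$ be the length of $J\cap[b_i,a_i)$, which is zero if $b_i\geq a_i$.
\begin{enumerate}
\item[(i)] If $\{\lambda>a\}\not\leq\{\mu>a\}$, then $a\in[b_i,a_i)$ for some $i$.
\item[(ii)] We have $w_i\leq4a_i\tau^-(a_i,b_i)$ and $\sum_iw_i^2\leq256\|f-f'\|^2/N$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from the definition of the list. By (\ref{length}), $w_i\leq2\tau^-(a_i,b_i)/N$, and if $w_i>0$ then $2/N\leq4a_i$. This gives the first bound. It also gives $w_i^2\leq8a_i\tau_i^2/N$, and so the second follows from Lemma \ref{energy}.
\end{proof}

\section{Almost Invariant Weights}\label{weights}

Let $f$ be a weight on $P$ supported in $P_1$. If a word $\omega$ is defined on the support of $f$, let $f^\omega$ be the transported function: $f^\omega(u\omega)=f(u)$, and $f^\omega$ is zero elsewhere. Set
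\[ \varepsilon(f)=\max\{\|f^\sigma-f\|:\sigma\text{ a letter}\}.\]
If $f$ is supported in $P_l$ and $\omega$ has length $l$, then $\|f^\omega-f\|\leq l\,\varepsilon(f)$ by the triangle inequality. We prove two lower bounds for $\varepsilon(f)$.

\begin{prop}\label{weak}
If $N\geq\log_p|P|$, then $\varepsilon(f)\geq1/(32e^2N)$.
\end{prop}
\begin{proof}
For $a\in J$, the subgroup $X(a)$ is non-trivial, normal in $P$ and contained in $P_1$. As the core is trivial, $X(a)\alpha\neq X(a)$ for some $j$ and some $\alpha\in A_j$. Only the coset $\Aut_P(R_j)\alpha$ matters, so a single $\alpha$ works for a subset of $J$ of length at least $1/(2e^2N)$. Apply Lemma \ref{crossing} to the weights $f$ and $f^\alpha$ on $R_j$. By the Cauchy--Schwarz inequality,
\[ \frac1{2e^2N}\leq\sum_iw_i\leq\Bigl(N\sum_iw_i^2\Bigr)^{1/2}\leq16\,\varepsilon(f).\qedhere\]
\end{proof}

Inside the abelian groups $V_m$, the constant can be made arbitrarily large.

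\begin{prop}\label{strong}
For each $\kappa\geq1$ there are $r_0$ and $N_0$, depending only on $e$ and $\kappa$, with the following property. Suppose that $2(m+r_0)\leq n$ and $N\geq\max(N_0,\log_p|V_{m+r_0}|)$. Then $\varepsilon(f)>\kappa/N$ for every weight $f$ on $P$ supported in $V_m$.
\end{prop}
\begin{proof}
Suppose that $\varepsilon(f)\leq\kappa/N$. Put
\[ q=(e^3+1)^c,\qquad\kappa'=2c\kappa,\qquad\delta=2^{-17}(q\kappa')^{-2}.\]
For an integer $h\geq1$, let $L_h=6r_h\kappa'/\sqrt\delta$, and fix an integer $h^*>h$ such that
\begin{equation}\label{star}
\frac{4L_h}{h^*}+\frac{16\kappa'}{\sqrt{h^*}}\leq\frac1{4q}.
\end{equation}
Given $h$, call a non-trivial layer of $f$ \emph{small}, \emph{medium} or \emph{large} according as its rank lies in $[1,h]$, $(h,h^*]$ or $(h^*,\infty)$. Among the first $\lceil1/\delta\rceil$ terms of the sequence $1,1^*,1^{**},\dots$, we can choose $h$ so that the sets $X^+(a)\setminus X(a)$ belonging to medium layers have total measure at most $\delta$.

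Let $r_0$ be the maximum of $c$ and of the numbers $r_h$ for all of these terms. For the chosen $h$, write $r=r_h$ and $\eta=L_h/N$. Taking $N_0$ large, we may assume that $\eta\leq1/2$. All slopes below are computed in the elementary abelian group $V_{m+r_0}$.

By Lemma \ref{central}, there are $t\in\gamma_h(P)$ and a word $\rho$ of length less than $r$ such that $s=t\rho\notin P_1$. For $a\in J$ we have $1\neq X(a)\leq P_c$, so Lemma \ref{rigid} gives a word $\omega$ of length $c$ with $X(a)\omega\neq X(a)\omega\theta_s$. Since $X(a)\trianglelefteq P$, only the equivalence class of $\omega$ matters. We may therefore fix one $\omega$ that works for a subset of $J$ of length at least $1/(2qN)$.

Consider the weights
\[ g_0=f^\rho,\qquad g_1=f^\omega,\qquad g_2=f^{\omega\theta_s},\]
with measures $\pi_0,\pi_1,\pi_2$ and slopes $\lambda_0,\lambda_1,\lambda_2$. Each slope is obtained by transporting that of $f$. We have
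\begin{equation}\label{distances}
\|g_1-g_2\|\leq\kappa'/N,\qquad\|g_0-g_1\|,\ \|g_0-g_2\|\leq r\kappa'/N.
\end{equation}
For each $v$ at which $f$ has a large layer, let $I_v=\{a:|\tau(v,a)|\leq\eta\}$. There are at most $N/h^*$ of these intervals; let $I$ be the complement of their union in $[0,\infty)$. Define
\[ U=\{u\neq1:\lambda_1(u)\in I,\ \tau^-(\lambda_1(u),\lambda_2(u))\geq1/(32qN)\}.\]

\medskip\noindent\textbf{Step 1}: \textit{We have $\pi_1(U)\geq4\delta$.} Let $(a_i,b_i)$ be the list of $(g_1,g_2)$. By Lemma \ref{crossing}(i), the intervals $[b_i,a_i)$ cover a subset of $J$ of length at least $1/(2qN)$.

For a given $v$, those intervals with $a_i\in I_v$ are contained in the union of $I_v$ and the one among them with least $b_i$. By (\ref{length}), $I_v\cap J$ has length at most $4\eta/N$. By Lemma \ref{crossing}(ii), the Cauchy--Schwarz inequality and (\ref{star}), the intervals with $a_i\notin I$ therefore cover a subset of $J$ of length at most
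\[ \frac N{h^*}\cdot\frac{4\eta}N+\Bigl(\frac N{h^*}\cdot\frac{256\kappa'^2}{N^3}\Bigr)^{1/2}\leq\frac1{4qN}.\]
Hence $\sum_{a_i\in I}w_i\geq1/(4qN)$.

Apply Lemma \ref{dominate} to the function equal to $-\tau^-(a,b)$ for $a\in I$ and to zero otherwise. Together with Lemma \ref{crossing}(ii), this yields
\[ \sum_{\lambda_1(u)\in I}\pi_1(u)\,\tau^-(\lambda_1(u),\lambda_2(u))\geq\sum_{a_i\in I}a_i\tau^-(a_i,b_i)\geq\frac1{16qN}.\]
The elements of $U$ contribute at least $1/(32qN)$ to the left-hand side. The Cauchy--Schwarz inequality and the bound for $S_1$ now give $(32qN)^{-2}\leq\pi_1(U)\cdot32\kappa'^2/N^2$, which is the claim.

\medskip\noindent\textbf{Step 2}: \textit{We have $\pi_0(U)\leq2\delta+2^{12}qr^2\kappa'^2/N$.} For $u$ in the support of $\pi_0$ and $i=1,2$, write $x_i(u)=\tau(\lambda_0(u),\lambda_i(u))$. By the bound for $S_1$, the set on which $|x_1|>\eta$ has $\pi_0$-measure at most $32r^2\kappa'^2/L_h^2\leq\delta$. If $u\in U$ and $|x_1(u)|\leq\eta$, then the layer at $\lambda_0(u)$ is not large, by the definition of $I$. The medium layers have measure at most $\delta$. It remains to estimate the measure of the set $U'$ of those $u\in U$ for which $|x_1(u)|\leq\eta$ and the layer at $\lambda_0(u)$ is small.

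The element $t\in\gamma_h(P)$ acts trivially on every $\mathbb F_pP$-module of dimension at most $h$. Hence $s$ acts trivially on the small layers of $g_0$. So for $u\in U'$, the coset $u\{\lambda_0>\lambda_0(u)\}$ is $s$-invariant. Since $\lambda_2(y^s)=\lambda_1(y)$ for all $y$, the functions $\lambda_1$ and $\lambda_2$ have the same maximum on this coset. The function $\bar\tau$ of Lemma \ref{energy} thus takes the same value at $u$ for $(g_0,g_1)$ as for $(g_0,g_2)$, and on $U'$ we have
\[ |x_1-x_2|\leq(\bar\tau-x_1)+(\bar\tau-x_2).\]
The bound for $S_3$ gives
\[ \sum_{u\in U'}\pi_0(u)\,|x_1(u)-x_2(u)|\leq64r^2\kappa'^2/N^2.\]
On the other hand, on $U'$ we have $\tau(\lambda_1,\lambda_2)=(x_2-x_1)/(1-x_1x_2)$ and $|x_1|\leq1/2$, so that $|x_1-x_2|\geq1/(64qN)$. Hence $\pi_0(U')\leq2^{12}qr^2\kappa'^2/N$, as needed.

\medskip
Finally, $|\pi_1(U)-\pi_0(U)|\leq\frac12\sum_u|\pi_1(u)-\pi_0(u)|\leq\|g_1-g_0\|$. The two steps and (\ref{distances}) give
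\[ 2\delta\leq(2^{12}qr_0^2\kappa'^2+r_0\kappa')/N,\]
which is false if $N_0$ is large enough.
\end{proof}

\section{The Random Walk}\label{walk}

Choose a random letter $\sigma$ as follows. With probability $1/2$ it is $\theta_x$, and with probability $1/2$ it is $\theta_x\alpha\theta_y$, where $x,y\in P$, the index $j$ and the element $\alpha\in A_j$ are chosen uniformly. On the space of real class functions on $P$ vanishing at the identity, define
\[ (Mf)(u)=\mathbb E\,f(u\sigma),\]
reading $f(u\sigma)$ as zero when $u\sigma$ is undefined. Since $\sigma$ and $\sigma^{-1}$ have the same distribution, $M$ is self-adjoint. It is the average of the identity and a contraction, so its eigenvalues lie in $[0,1]$.

Write $\Delta=1-M$. Each coset $\Aut_P(R_j)\alpha$ is chosen with probability at least $1/(2e^2)$. So if $f$ is a weight supported in $P_1$, then
\begin{equation}\label{dirichlet}
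\langle\Delta f,f\rangle=\tfrac12\,\mathbb E\|f^\sigma-f\|^2\geq\varepsilon(f)^2/(4e^2).
\end{equation}
For arbitrary $f$ we have $\langle\Delta f,f\rangle\geq\langle\Delta|f|,|f|\rangle$.

Let $\sigma_1,\sigma_2,\dots$ be independent random letters, and write $\omega_{ij}=\sigma_{i+1}\cdots\sigma_j$. Let $\zeta$ be the indicator function of $Z\setminus\{1\}$. Then
\[ \beta(m)=\langle M^m\zeta,\zeta\rangle \]
is the expected number of non-trivial elements of $Z$ that $\omega_{0m}$ maps into $Z$. It is a non-increasing function of $m$.

\begin{lem}\label{lower}
There is a bounded number $K_1$ such that $\beta(n-2c)\geq1/(K_1n^6)$.
\end{lem}
\begin{proof}
Let $\Pi$ be multiplication by the indicator function of $P_1$, and let $N=D(n+1)\geq\log_p|P|$. By Proposition \ref{weak} and (\ref{dirichlet}), the norm of $\Pi M\Pi$ is at most $1-2^{-12}e^{-6}N^{-2}$. Let $\chi$ be the indicator function of $P_1\setminus\{1\}$. The probability that $z\omega_{0j}\in P_1$ for all $j\leq T$ is
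\[ \bigl((\Pi M\Pi)^T\chi\bigr)(z)\leq(1-2^{-12}e^{-6}N^{-2})^T\,p^{N/2}.\]
This is at most $1/2$ when $T$ is a suitable bounded multiple of $n^3$.

Call an interval $[i,j]$ \emph{good} if $\omega_{ij}$ and $\omega_{ij}^{-1}$ are both defined on $Z$, and $[Z\omega_{ij},Z]=1$. In that case $[Z,Z\omega_{ij}^{-1}]=1$ as well, so $Z\omega_{ij}$ and $Z\omega_{ij}^{-1}$ lie in $P_1$ by (\ref{centralizer}). Hence, with probability at least $1/2$, some subinterval of $[0,T]$ is not good.

Take a minimal such interval $[i,j]$, and write $\omega=\omega_{ij}$. As $Z$ is abelian, $i<j$. Since $[i,j-1]$ and $[i+1,j]$ are good, $Z$ lies in both the domain and the image of $\omega$. Now $Z$ is normal in the domain, so $Z\omega$ is normal in the image. Thus $Z$ and $Z\omega$ normalize each other, and
\[ 1\neq[Z\omega,Z]\leq Z\omega\cap Z.\]
Moreover, $j-i>n-2c$ by (\ref{commute}). There are at most $T^2$ choices of $i<j$, and so $1/2\leq T^2\beta(n-2c)$.
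\end{proof}

\begin{lem}\label{upper}
There is a bounded number $K_2$ such that $\beta(m)\leq K_2m^{-7}$ for $1\leq m\leq n$.
\end{lem}
\begin{proof}
Let $\nu$ be the spectral measure of $\Delta$ at $\zeta$. This is the finitely supported measure on $[0,1]$ for which $\langle g(\Delta)\zeta,\zeta\rangle=\int g\,d\nu$ for all polynomials $g$. Its total mass is $|Z|-1$.

If $g$ has degree at most $l\leq n/4$, then $g(\Delta)\zeta$ is supported in $V_{c+l}$. Apply (\ref{dirichlet}) and Proposition \ref{strong}, with $N=2Dl$, to the normalized absolute value of this function. We find that for every $K$ there is $l_0$, depending only on $e$ and $K$, such that
\begin{equation}\label{gap}
\int xg(x)^2\,d\nu\geq Kl^{-2}\int g(x)^2\,d\nu\qquad\text{if }\deg g\leq l\text{ and }l_0\leq l\leq n/4.
\end{equation}
We take $K=25\cdot3^{10}\cdot2^{24}$.

Choose an integer $b$ with $1\leq b\leq\lceil\sqrt n\rceil$ that maximizes $\Lambda=b^{14}\nu([0,b^{-2}])$. Then $\Lambda>0$, and comparison with the integer $\max(1,\lfloor x^{-1/2}\rfloor)$ gives
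\begin{equation}\label{mass}
\nu([0,x])\leq2^{14}\Lambda x^7\qquad\text{for }x\geq\lceil\sqrt n\rceil^{-2}.
\end{equation}
Let $F$ be the Fej\'er polynomial, of degree $b-1$, given by
\[ F(\sin^2y)=\frac{\sin^2(by)}{b^2\sin^2y}.\]
On $[0,1]$ it satisfies $0\leq F(x)\leq\min(1,1/(b^2x))$, and on $[0,b^{-2}]$ it satisfies $F\geq1/3$. For $g=F^5$ we have $\int g^2\,d\nu\geq3^{-10}\Lambda b^{-14}$. Cutting the range at the points $2^ib^{-2}$ and using (\ref{mass}), we also have
\[ \int xg^2\,d\nu\leq b^{-2}\int F^9\,d\nu\leq\Lambda b^{-16}\Bigl(1+\sum_{i\geq1}2^{-9(i-1)}\,2^{14+7i}\Bigr)\leq2^{23}\Lambda b^{-16}.\]
So the inequality in (\ref{gap}) fails for $l=5b$. As $n$ is large, $5b\leq n/4$, and therefore $5b<l_0$. Thus $b$ is bounded, and hence so is $\Lambda$. For $1\leq m\leq n$, we conclude from (\ref{mass}) that
\[ \beta(m)=\int(1-x)^m\,d\nu\leq\sum_{i\geq1}\exp(1-i)\,\nu([0,i/m])\leq K_2m^{-7}.\qedhere\]
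\end{proof}

Lemmas \ref{lower} and \ref{upper} give $(n-2c)^7\leq K_1K_2n^6$. Hence $n$ is bounded, and Theorem \ref{main} is proved.

\section{Theorems \ref{A} to \ref{D}}\label{final}

\begin{proof}[Proof of Theorem \ref{C}]
We first claim that the core of any family of $l$ irreducible pairs $(R_j,A_j)$ lying in $\F$, with $|P:R_j|\leq m$, has index bounded in terms of $d$, $l$ and $m$. This is trivial for $l=0$. In general, the cores $C_j$ of the subfamilies of size $l-1$ have bounded index by induction. The groups $A_j$ and $B_j$ lie in $\Aut_\F(R_j)$ and $\Aut_\F(C_j)$ respectively, so Lemma \ref{outbound} bounds $|A_j:\Aut_P(R_j)|$ and $|B_j:\Aut_P(C_j)|$. The claim now follows from Theorem \ref{main}.

Apply the claim to the pairs given by Lemma \ref{generation} for $\phi_1,\dots,\phi_k$. We obtain a normal subgroup $C$ of bounded index such that each $\phi_i$ extends to a morphism restricting to an automorphism of $C$. Let $Y$ be the intersection of $C$ with the domains of the $\phi_i$, and let $Q$ be the intersection of the images of $Y$ under $\Aut_\F(C)$. By Lemma \ref{outbound} there are boundedly many such images, so $Q$ has the required properties.
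\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $E$ run over $P$ and a set of representatives for the classes of essential subgroups, and for each $E$ take a transversal to $\Inn(E)$ in $\Aut_\F(E)$. This gives at most $d(d+1)$ morphisms, and together with $\Inn(P)$ they generate $\F$. The subgroup $Q$ provided by Theorem \ref{C} therefore satisfies $\F=\Norm_\F(Q)$, which proves Theorem \ref{A}.

If $\Orth_p(\F)=1$, then $|P|\leq f_1(d)$. There are finitely many such groups, and each supports finitely many fusion systems, so Theorem \ref{B} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
The system $\F$ is $d$-bounded, since $P$ and the essential subgroups are centric and radical. In fact,
\begin{equation}\label{radical}
|\Aut_\F(X):\Orth_p(\Aut_\F(X))|\leq d\qquad\text{for all }X\leq P.
\end{equation}
To see this, take $X$ fully normalized. If it is not both centric and radical, then the preimage $Y$ of $\Orth_p(\Aut_\F(X))$ in $\Norm_P(X)$ is larger than $X$. By (F1), $\Aut_\F(X)$ is a section of $\Aut_\F(Y)$, and (\ref{radical}) follows by induction on the index. In particular $|\Out_\F(X)|\leq d\,|P:X|$, so Theorem \ref{fong} is not needed here.

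For $1\neq X\trianglelefteq P$, let $Q_X=\Orth_p(\Norm_\F(X))$ and $A_X=\Aut_{\Norm_\F(X)}(Q_X)$. By \cite[Proposition C]{bcglo}, the constrained system $\Norm_\F(X)$ is the fusion system of a finite group $G$ with $\Cent_G(\Orth_p(G))\leq\Orth_p(G)$. Then $\Orth_p(G)$ is normal, centric and radical in $\Norm_\F(X)$, so it equals $Q_X$, and $\Orth_p(A_X)=\Inn(Q_X)$. By (\ref{radical}),
\[ |P:Q_X|\leq|A_X:\Inn(Q_X)|\leq d.\]

Suppose that some family of the pairs $(Q_X,A_X)$ has core $C\neq1$. For each $X$ in the family, every morphism of $\Norm_\F(X)$ extends to $Q_X$, and so $\Norm_\F(X)\subseteq\Norm_\F(C)$. By Stancu's criterion \cite[Theorem C]{craven}, a subgroup controls fusion if and only if it is strongly closed and has a central series of weakly closed subgroups. Thus $Q_C$ controls fusion in each of these subsystems $\Norm_\F(X)$. It follows that $Q_C\leq C$, and $|P:C|\leq d$.

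If the family of all the pairs $(Q_X,A_X)$ has non-trivial core, then this core is the required subgroup $Q$. Otherwise, choose pairs one at a time, decreasing the core at each step. By the previous paragraph, the core is trivial after at most $1+\log_2d$ steps. Theorem \ref{C}, applied to transversals to $\Inn(Q_X)$ in the chosen groups $A_X$, now bounds $|P|$.
\end{proof}

\end{document}
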